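\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\def\eps{{\varepsilon}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\ov}{\overline}
\newcommand{\step}[2]{\medskip\noindent\textbf{#1} \emph{#2}}

\begin{document}

\title[Hamilton cycles in $t$-connected regular graphs]{Hamilton cycles in regular graphs: the Bollob\'as--H\"aggkvist problem for arbitrary connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
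Bollob\'as and H\"aggkvist conjectured that every $t$-connected $D$-regular graph on $n\le (t+1)D$ vertices is Hamiltonian. This is false for each $t\ge 4$. We prove that it holds for all $t$ in graphs of toughness at least $1+\eps$, provided that $n$ is large and $D\ge \sqrt n\log^{13}n$. Toughness $1$ is not enough, and the bound on $D$ is best possible up to the logarithmic factor. The proof uses the topological version of Hall's theorem in place of robust expansion.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to show that the Bollob\'as--H\"aggkvist conjecture, which fails as soon as the connectivity is at least four, fails for essentially one reason only. Dirac's theorem guarantees a Hamilton cycle in any graph on $n\ge3$ vertices with minimum degree at least $n/2$. Bollob\'as~\cite{egt} and H\"aggkvist (see~\cite{jackson}) proposed that in a regular graph one can trade degree for connectivity: \emph{a $D$-regular graph on $n$ vertices should be Hamiltonian whenever it is $t$-connected and $D\ge n/(t+1)$.} Since $t\le D$, this is a statement about graphs whose degree may be as small as about $\sqrt n$.

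Jackson~\cite{jackson} proved the case $t=2$. K\"uhn, Lo, Osthus and Staden~\cite{klos2} proved the case $t=3$ for large $n$. For every $t\ge4$ there are counterexamples, due to Jung~\cite{jung} and to Jackson, Li and Zhu~\cite{jlz}. The positive results for larger $t$ concern long cycles in dense graphs. In particular, it is shown in~\cite{klos} that if $t$ is fixed and $D\ge(1/(t+1)+\eps)n$, then there is a cycle of length $(1-o(1))n$.

The counterexamples of~\cite{jlz,jung} violate an obvious necessary condition. Following Chv\'atal~\cite{chvatal}, call $G$ \emph{$\tau$-tough} if $|S|\ge\tau c$ whenever $G-S$ has $c\ge2$ components. Hamiltonian graphs are $1$-tough, and these examples are not. Adding $1$-toughness to the hypotheses does not repair the conjecture, as the graphs of Meredith~\cite{meredith} show. We prove that any constant larger than $1$ does, for all $t$ simultaneously and in almost the whole range of degrees.

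\begin{theorem}\label{tough}
For every $\eps>0$ there is an $n_0$ such that the following holds for all $n\ge n_0$ and all $t\ge1$. Let $G$ be a $t$-connected $D$-regular graph on $n$ vertices with $D\ge n/(t+1)$ and $D\ge\sqrt n\log^{13}n$. If $G$ is $(1+\eps)$-tough, then $G$ is Hamiltonian.
\end{theorem}

The second bound on $D$ cannot be omitted: for small $\eps$ the statement becomes false when $D=\Theta(\sqrt n)$ (Proposition~\ref{nets}). We do not know whether the logarithmic factor is needed.

Theorem~\ref{tough} follows from a description of the counterexamples. Write $\ov X:=V(G)\setminus X$, and let $e(X,Y)$ be the number of pairs $(x,y)\in X\times Y$ with $xy\in E(G)$. An \emph{$\eps$-barrier} in a $D$-regular graph $G$ on $n$ vertices is a pair $(J,K)$ of disjoint vertex sets such that
\begin{itemize}
\item[(B1)] $|J|\ge D/2$;
\item[(B2)] $e(J,\ov K)+e(K,\ov J)\le n\log^{13}n$;
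\item[(B3)] some set of at most $\eps|J|$ vertices meets every edge which joins a vertex of $J$ to a vertex of $\ov K$.
\end{itemize}
So $J\cup K$ is very nearly a bipartite component of $G$, and most of $J$ is an independent set whose neighbourhood is hardly larger than itself. The examples of~\cite{jlz,jung,meredith} are all built around such pairs.

\begin{theorem}\label{main}
For every $0<\eps\le1$ there is an $n_0$ such that the following holds for all $n\ge n_0$ and all $t\ge1$. Let $G$ be a $t$-connected $D$-regular graph on $n$ vertices with $D\ge n/(t+1)$ and $D\ge\sqrt n\log^{13}n$. Then $G$ is Hamiltonian or contains an $\eps$-barrier. In either case, $G$ has a cycle which misses at most $(n/D)^2\log^{16}n=o(n)$ vertices.
\end{theorem}

Here the conjectured bound $n/(t+1)$ is the correct one: it cannot be lowered by $2$. By (B2), a graph with a barrier has an eigenvalue below $-(1-1/\log n)D$. So the conjecture also holds, in our range of degrees, for all graphs without such an eigenvalue. Nothing is assumed about the second largest eigenvalue.

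Several recent results are close to ours. Shan~\cite{shan} proved that dense almost regular graphs are Hamiltonian if they are $4$-tough. This needs no further connectivity, but the degree has to be linear in $n$. Christoph, Hunter and Sudakov~\cite{chs} found almost spanning cycles in graphs of polylogarithmic toughness. For sparse regular graphs, Letzter, Methuku and Sudakov~\cite{lms} found almost spanning cycles in sublinear expanders, and Brada\v c and Janzer~\cite{bj} found Hamilton cycles in those which are bipartite or far from bipartite. Both results require only polylogarithmic degree, but they rely on expansion, whereas our graphs may be cut in half by deleting about $n/D$ vertices.

Section~\ref{examples} describes the examples just mentioned, and Section~\ref{sketch} outlines the argument. We collect notation and tools in Section~\ref{prelims}. The three stages of the proof occupy Sections~\ref{sectour}--\ref{seccover}, and we combine them in Section~\ref{proof}.

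\section{The extremal examples}\label{examples}

We first recall the example of~\cite{jlz,jung}. Let $4$ divide $D$ and take a complete bipartite graph with classes $A,B$, where $|A|=D$ and $|B|=D-1$. Add two copies of $K_{D+1}$, delete a matching of size $D/4$ from each, and match the $D$ endvertices of the deleted edges to $A$. Removing $A$ leaves $D+1$ components, so there is no Hamilton cycle. The pair $(B,A)$ is a barrier.

Meredith's graphs~\cite{meredith} show that we cannot take $\eps=0$ in Theorem~\ref{tough}. Let $3$ divide $D$ and replace each edge of the Petersen graph by $D/3$ parallel edges. Then replace each vertex by a copy of $K_{D,D-1}$, attaching its $D$ edges to distinct vertices of the larger class. The resulting graph has $20D-10$ vertices. It is $D$-regular and $D$-connected, and hence $1$-tough. A Hamilton cycle would use exactly two of the edges leaving each copy of $K_{D,D-1}$, and so would yield a Hamilton cycle in the Petersen graph.

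Next we consider the bound $n/(t+1)$ in Theorem~\ref{main}. Fix $t$ and let $D$ be a large multiple of $2(t+1)$. Take $t+1$ copies of $K_{D+1}$ and a set $S$ of $t$ further vertices. From each copy delete a matching which covers $tD/(t+1)$ vertices, and divide these vertices equally among the vertices of $S$ as new neighbours. This graph is $t$-connected, $D$-regular and not Hamiltonian, and $D>n/(t+1)-2$. Any $D/2$ vertices span $\Omega(D^2)$ edges, so there is no barrier.

Finally, we show that Theorem~\ref{tough} does not extend to degrees of order $\sqrt n$.

\begin{proposition}\label{nets}
For every sufficiently large multiple $D$ of $120$ there is a non-Hamiltonian $D$-regular graph on at most $D^2/6$ vertices which is $(D/3)$-connected and $(81/80)$-tough.
\end{proposition}

\begin{proof}
A \emph{block} is obtained from $K_{D+1}$ by deleting the edges of a path $yxy'$ and of a matching of size $D/4-1$ which avoids this path. Let $g:=D/20$. Take $3g$ blocks, group them into triples, and in each triple add a triangle on the three copies of $x$. Add sets $A_1,A_2$ of size $D/2$, and join $A:=A_1\cup A_2$ completely to a new set $B$ of size $D-3g/2$. In half of the blocks, match the $D/2$ vertices of degree $D-1$ to $A_1$. In the other half, match them to $A_2$. The resulting graph $G$ has the required order, degree and connectivity. No triple has a Hamilton path, since such a path would need an end in each of its three blocks. So at least $|B|+2g>|A|$ paths are needed to partition $G-A$, and $G$ is not Hamiltonian.

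Suppose that $G-S$ has $c\ge2$ components. Removing $S$ splits a block into at most two pieces, and splits it only if at least $D-2$ of its vertices lie in $S$. So a triple with $r$ vertices in $S$ splits into at most $\min\{r+1,6\}$ pieces. If $A\subseteq S$, this gives $c\le|B|+g+|S|-D=|S|-g/2$ and $c\le|B|+6g\le40g$. Hence $|S|\ge81c/80$. If $A\not\subseteq S$, then at most one component meets $B$. Any other component which avoids the blocks is a single vertex of $A$, and has $3g/2$ neighbours in $S$ which have no other neighbour in $A$. As $|S|\ge D/3$, we obtain $c\le3g+1+O(|S|/D)\le|S|/2$.
\end{proof}

\section{Sketch of the proof}\label{sketch}

\subsection{A short cycle through the expanding parts}

The proof for $t=3$ in~\cite{klos,klos2} partitions $G$ into at most four robust expanders, joins them by a few paths, and then covers each of them separately. We keep the idea of first finding a small Eulerian system of paths. But our graphs are sparse and the number of pieces is unbounded, so the robust partition is not available. We use a much weaker structure: a maximal family of edge-disjoint expanding subgraphs, which we call \emph{hubs}. They serve only to provide short connecting paths. In Section~\ref{sectour} we join all the hubs using $(n/D)\log^{O(1)}n$ vertices. This is the only stage which needs the hypotheses of the conjecture.

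In Section~\ref{secports} we choose a random set of vertices, called \emph{ports}, and build a short cycle $C$. Each port is an end of a path which is attached to $C$ by a \emph{switch}. The switch allows us to merge any cycle through this path with $C$, without changing the set of vertices covered.

\subsection{Covering the rest of the graph}

It remains to partition the other vertices into cycles, each of which passes through a port. We do this in one step for the whole graph. Hall's theorem tells us when a digraph has a spanning collection of disjoint cycles. In Section~\ref{seccover} we use the topological Hall theorem to show that, if Hall's condition holds with a suitable surplus, then all these cycles can be made to meet a prescribed set. The surplus required for a set $Y$ is a domination number.

Regularity provides this surplus unless $Y$ is close to a union of components and of vertex classes of bipartite components. If a class of the second kind occurs, the surplus comes from the absence of a barrier. Otherwise we need an exact count, and the surplus comes from the ports.

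\section{Notation, definitions and general tools}\label{prelims}

\subsection{General notation}

Logarithms are to base $2$, and $|H|$ is the order of a graph $H$. We write $N(X):=\bigcup_{x\in X}N(x)$ and $d_X(v):=|N(v)\cap X|$. Paths may consist of a single vertex. A multigraph is \emph{Eulerian} if it is connected and all its degrees are even. Loops are allowed.

Throughout Sections~\ref{prelims}--\ref{seccover} we fix $0<\eps\le1$ and assume that $n$ is large in terms of $\eps$. Constants implicit in $O(\cdot)$ may depend on $\eps$. We let $G$ be a $D$-regular graph on a set $V$ of $n$ vertices, with $D\ge\sqrt n\log^{13}n$, and put
\begin{equation}\label{params}
\beta:=\eps/1000,\qquad m:=n/D,\qquad \ell:=\lceil\log^3n\rceil,\qquad s:=2m\ell^4.
\end{equation}
Thus $D\ge m\ell^8$. A set $B\subseteq V$ is \emph{sparse} if $d_B(v)\le D/\ell$ for all $v\in V$.

We use Chernoff's bounds in the following form. If $X$ is a sum of independent random variables with values in $[0,b]$, then
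\[
\pr(X\le\ex X/2)\le e^{-\ex X/(8b)}\qquad\text{and}\qquad\pr(X\ge x)\le e^{-x/(6b)}\ \text{ for all }x\ge2\ex X.
\]
The next fact follows by choosing $T$ at random.

\begin{fact}\label{dominate}
Let $Z,W$ be vertex sets in a digraph on at most $n$ vertices. If each vertex of $Z$ has at least $d>0$ outneighbours in $W$, then some $T\subseteq W$ with $|T|\le\lceil|W|(\log n)/d\rceil$ contains an outneighbour of each vertex of $Z$.
\end{fact}

\subsection{Hubs}

A \emph{hub} is a bipartite subgraph $H$ of $G$ with $\delta(H)\ge\beta D$ such that
\begin{equation}\label{expand}
e_H(X,V(H)\setminus X)\ge\frac{\beta D|X|}{2\log n}\qquad\text{for all }X\subseteq V(H)\text{ with }|X|\le|H|/2.
\end{equation}
Fix a maximal family $\cH$ of edge-disjoint hubs. From now on, `hub' means a member of $\cH$. Each hub has at least $\beta^2D^2$ edges, so $|\cH|=O(m)$. Let $G_0$ be the spanning subgraph formed by the edges in no hub, and let $U$ be the set of vertices in no hub. For each $v\notin U$ fix a hub $H(v)$ containing $v$, and let $N^*(v)$ be the neighbourhood of $v$ in $H(v)$. For $v\in U$ let $N^*(v):=N(v)$. Put $N^*(X):=\bigcup_{x\in X}N^*(x)$.

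The following argument is the one used by Tomon~\cite{tomon} to find expanders.

\begin{proposition}\label{leftover}
For all $S\subseteq V$ we have $e(G_0[S])\le4\beta D|S|$.
\end{proposition}

\begin{proof}
Suppose not, and let $\alpha:=1/\log n$. Then $G_0[S]$ has a bipartite subgraph with more than $\beta D|S|^{1+\alpha}$ edges. Choose a bipartite subgraph $H$ of $G_0$ which maximises $\gamma:=e(H)/|H|^{1+\alpha}$, so that $\gamma\ge\beta D$. Let $h:=|H|$. A set $X$ of $x$ vertices of $H$ meets at least $\gamma h^{1+\alpha}-\gamma(h-x)^{1+\alpha}\ge\gamma xh^\alpha$ edges of $H$. In particular, $\delta(H)\ge\beta D$. If $1\le x\le h/2$, then at least $\gamma x(h^\alpha-x^\alpha)\ge\gamma x\alpha/2$ of these edges leave $X$. So $H$ could be added to $\cH$, a contradiction.
\end{proof}

\begin{proposition}\label{connect}
Let $H$ be a hub and let $B$ be sparse. Then any two vertices $x,y$ of $H$ are joined by a path in $H$ which has at most $\ell$ vertices and no inner vertex in $B$. In particular, $H-B$ is connected.
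\end{proposition}

\begin{proof}
Let $H':=H-(B\setminus\{x,y\})$. By~\eqref{expand}, each $X\subseteq V(H')$ with $|X|\le|H|/2$ sends at least $\beta D|X|/(3\log n)$ edges to $V(H')\setminus X$. So it has at least $\beta|X|/(3\log n)$ neighbours there. Hence the balls of radius $O(\log^2n)$ around $x$ and $y$ in $H'$ both have more than $|H|/2$ vertices.
\end{proof}

\subsection{Random walks}

The \emph{stopped walk} $\omega_w$ from a vertex $w$ is the simple random walk $w=x_1,x_2,\dots$ in $G$, stopped at the first $i$ such that $x_i\notin U$ or $i=\ell$. We also write $\omega_w$ for its vertex set.

\begin{proposition}\label{walks}
\begin{itemize}
\item[(i)] For each $x\in V$ we have $\sum_{w\in V}\pr(x\in\omega_w)\le\ell$.
\item[(ii)] $\sum_{w\in V}\pr(\omega_w\subseteq U)\le1$.
\item[(iii)] If $|B|\le D/\ell^2$, then each $v\notin B$ is joined to a hub by a path in $G-B$ with at most $\ell+1$ vertices.
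\end{itemize}
\end{proposition}

\begin{proof}
Part (i) holds because the transition matrix of the simple random walk is doubly stochastic. By Proposition~\ref{leftover}, we can orient $G[U]$ so that all outdegrees are at most $8\beta D\le D/100$. Consider the walks with $k:=\ell-1$ steps in $G[U]$ which have a given pattern of forward and backward steps. When read from a suitable end, they have at least $k/2$ forward steps, so there are at most $n(D/10)^k$ of them. Thus the sum in (ii) is at most $n5^{-k}\le1$. By (i) and (ii), the expected number of $w\in N(v)$ for which $\omega_w$ meets $B$ or stays in $U$ is at most $\ell|B|+1<D$. This gives (iii).
\end{proof}

\subsection{Approximating cuts}

For $M,Y\subseteq V$, let $\partial(M,Y):=e(M,\ov Y)+e(\ov M,Y)$. Since $G$ is regular,
\begin{equation}\label{count}
D(|M|-|Y|)=\partial(M,Y)-2e(\ov M,Y).
\end{equation}
The next lemma will allow us to take a union bound over all pairs $(M,Y)$.

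\begin{lemma}\label{net}
There is a family $\cN$ of $2^{O(m)}$ pairs of subsets of $V$ with the following property. For all $M,Y\subseteq V$ there are $(M^*,Y^*)\in\cN$ and $\Delta\subseteq V$ such that
\begin{itemize}
\item[(i)] $\partial(M^*,Y^*)\le\partial(M,Y)$ and $|\Delta|\le\ell\,\partial(M,Y)/D$;
\item[(ii)] $\Delta$ contains $M\triangle M^*$ and $Y\triangle Y^*$;
\item[(iii)] if $uv$ is an edge of a hub and $u,v\notin\Delta$, then $v\in M$ if and only if $u\in Y$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\widetilde G$ have vertices $v^+,v^-$ for each $v\in V$, and edges $u^+v^-,v^+u^-$ for each $uv\in E(G)$. Identify $(M,Y)$ with $X:=M^+\cup Y^-$, so that $\partial:=\partial(M,Y)$ is the number of edges leaving $X$. Each hub is bipartite, so it gives rise to two disjoint copies of itself in $\widetilde G$. The \emph{type} of $X$ records, for each of these $2|\cH|$ copies, whether $X$ contains more than half of its vertices. If so, the vertices of the copy outside $X$ are \emph{exceptional} for $X$, and otherwise those inside $X$ are. The copies are edge-disjoint, so by~\eqref{expand} at most $2\partial\log n/(\beta D)$ vertices are exceptional for $X$.

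Let $\cN$ contain one set of each type that occurs, chosen so that as few edges as possible leave it. Let $X^*\in\cN$ have the same type as $X$, and let $S:=X\triangle X^*$. A vertex of $S$ which lies in a copy of a hub is exceptional for $X$ or for $X^*$. At most $2\partial$ edges leave $S$, and by Proposition~\ref{leftover} at most $8\beta D|S|$ edges inside $S$ come from $G_0$. Summing degrees over $S$ gives
\[
D|S|\le4\partial\log n/\beta+2\partial+16\beta D|S|.
\]
So $|S|=O(\partial\log n/D)$. Let $\Delta$ consist of those $v$ for which $v^+$ or $v^-$ lies in $S$ or is exceptional for~$X$.
\end{proof}

\section{Joining the hubs by a short tour}\label{sectour}

A \emph{link} is a path with at least one edge, each of whose ends is assigned to a hub containing it. Let $\emptyset\ne\cA\subseteq\cH$, and let $\cL$ be a set of disjoint links whose ends are assigned to hubs in $\cA$. The \emph{reduced multigraph} of $\cL$ has vertex set $\cA$ and one edge for each link, joining its two hubs. We call $\cL$ an \emph{$\cA$-tour} if this multigraph is Eulerian. Every $\cA$-tour contains one with at most $2|\cA|$ links: fix a spanning tree of the reduced multigraph and repeatedly delete cycles formed by the other edges.

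This section is devoted to the following lemma.

\begin{lemma}\label{tour}
Suppose that $t\ge3$, that $G$ is $t$-connected and that $n\le(t+1)D$. Then $G$ contains an $\cH$-tour with at most $m\ell^4$ vertices.
\end{lemma}

By decreasing $t$ we may assume that $t\le m+3$. Let $s_0:=m\ell^4/10$.

\subsection{The extremal case}

\begin{proposition}\label{components}
If $|S|\le D/2$, then any $k$ components of $G-S$ together have at least $k(D+1)-2|S|$ vertices.
\end{proposition}

\begin{proof}
Each component $X$ has more than $D/2$ vertices, so one of them has at most $2e(X,S)/D$ neighbours in $S$. Thus $|X|\ge D+1-2e(X,S)/D$. Now sum over the components.
\end{proof}

We need the following result of Watkins and Mesner.

\begin{theorem}[\cite{wm}]\label{watkins}
Let $t\ge3$. If some $t+1$ vertices of a $t$-connected graph do not lie on a common cycle, then there is a set of $t$ vertices whose removal leaves at least $t+1$ components.
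\end{theorem}

\begin{lemma}\label{extremal}
Lemma~\ref{tour} holds if $G-S$ has more than $t$ components for some set $S$ with $|S|\le s_0$.
\end{lemma}

\begin{proof}
By Proposition~\ref{components}, $G-S$ has exactly $t+1$ components, each of order at most $D+|S|$. So each vertex of $G-S$ is adjacent to all but at most $2|S|$ vertices of its component.

Obtain $G^+$ from $G$ by adding, for each component, a new vertex joined to all of it. Then $G^+$ is $t$-connected. Suppose that $|S'|=t$ and $G^+-S'$ has at least $t+1$ components. Each of them meets $V$, so $G-(S'\cap V)$ also has at least $t+1$ components. Proposition~\ref{components} then gives $n\ge(t+1)(D+1)-t>(t+1)D$, a contradiction. So by Theorem~\ref{watkins}, some cycle of $G^+$ contains all the new vertices. Keep only those edges of this cycle which meet $S$. They form at most $|S|$ disjoint paths, with at most $3|S|$ vertices in total. These paths define an Eulerian multigraph on the set of components of $G-S$.

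By Propositions~\ref{connect} and~\ref{walks}(iii), each hub meets exactly one component, and each component $X$ meets some hub $H_X$. Every vertex of $X$ has at least $\beta D$ neighbours in each hub which meets $X$. So we can extend each path end in $X$ by one edge into $H_X$. We can also join each further hub which meets $X$ to $H_X$ by two links, each consisting of one edge. We choose all new vertices greedily to be distinct. This gives an $\cH$-tour with at most $5|S|+4|\cH|\le m\ell^4$ vertices.
\end{proof}

\subsection{Proof of Lemma~\ref{tour}}

By Lemma~\ref{extremal}, we may assume that deleting at most $s_0$ vertices never leaves more than $t$ components. We will enlarge a tour repeatedly, combining the rerouting argument of Chv\'atal and Erd\H os~\cite{ce} with the contraction method of Catlin~\cite{catlin}. The difficulty is to keep the tour short.

Call a link \emph{short} if it has at most $3\ell$ vertices. The \emph{excess} of a set $\cL$ of links is $\sum_{L\in\cL}\max\{|L|-3\ell,0\}$. Choose a non-empty $\cA\subseteq\cH$, with $h:=|\cH\setminus\cA|$ as small as possible, for which there is an $\cA$-tour $\cL$ of excess at most
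\[
m\ell^3\sum_{h<i\le|\cH|}\frac1i.
\]
(The empty tour on one hub qualifies.) We may assume that $|\cL|\le2|\cH|$, and so $|V(\cL)|\le s_0/2$. It suffices to show that $h=0$, so suppose that $h\ge1$.

\step{Step 1.}{Grouping the hubs.}
Let $\cL'$ be a maximal set of short links, disjoint from each other and from $V(\cL)$, such that in the reduced multigraph of $\cL'$ on $\cH$ any $k\ge1$ hubs span at most $4(k-1)$ edges. If two intersecting sets of hubs attain this bound, then so does their union. So the maximal sets attaining it partition $\cH$. We call them \emph{clusters}. The \emph{inner links} of a cluster are those links of $\cL'$ which have both ends assigned to hubs in it. By Nash-Williams' theorem~\cite{nw}, a multigraph in which any $k\ge1$ vertices span at most $4(k-1)$ edges is a union of four forests. So the inner links of each cluster form four edge-disjoint spanning trees on it. This has the following consequence.

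\begin{itemize}
\item[($*$)] Let $\cM$ be a set of disjoint links which defines an Eulerian multigraph on some set of clusters, and which meets at most two inner links of each of these clusters. Then adding suitable inner links to $\cM$ gives a tour on the union of these clusters, with the same excess as $\cM$.
\end{itemize}

Indeed, in each of these clusters two of the trees avoid $\cM$. Add all links of the first tree. The number of hubs of odd degree in the cluster is even, so we can correct all parities with links of the second tree.

Applying ($*$) to $\cL$ and using the minimality of $h$, we see that $\cA$ is a union of clusters. Call these clusters \emph{old} and the others \emph{new}.

Let $S:=V(\cL)\cup V(\cL')$. Then $|V(\cL')|=O(m\ell)$ and $|S|\le s_0$. By the maximality of $\cL'$, two hubs lie in the same cluster if they are joined by a walk in $G-S$ with at most $3\ell$ vertices. (If they share a vertex outside $S$, use an edge of one of them as a link.) Together with Proposition~\ref{walks}(iii), this shows that the hubs which meet a given component of $G-S$ belong to exactly one cluster. For each cluster $\cC$, let $X_\cC$ be the union of the components of $G-S$ which meet its hubs. Let $W_\cC$ consist of $X_\cC$ and the vertices of the inner links of $\cC$. The sets $W_\cC$ are disjoint, and have the following property.

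\begin{itemize}
\item[($**$)] Any one or two vertices of $W_\cC$ can be joined to hubs in $\cC$ by disjoint paths in $G[W_\cC]$, each of which has at most $3\ell$ vertices and meets at most one inner link.
\end{itemize}

For a vertex of $X_\cC$, use Proposition~\ref{walks}(iii). For a vertex on an inner link, follow this link to an end, going in opposite directions if both vertices lie on the same link.

\step{Step 2.}{Counting the spare connectivity.}
Let $\kappa$ be the number of old clusters and let $\sigma:=t-\kappa$. Since $G-S$ has at most $t$ components, we have $\sigma\ge1$. Let $X$ be the union of the sets $X_\cC$ over all new clusters. Proposition~\ref{components} gives
\[
|X|\le(t+1)D-\kappa(D+1)+2|S|\le3\sigma D.
\]
Each hub outside $\cA$ has at least $\beta^2D^2/2$ edges inside $X$. So $h=O(\sigma)$.

\step{Step 3.}{Finding a short detour.}
Direct the links of $\cL$ along an Euler tour of their reduced multigraph. For each old cluster $\cC$, let $\Omega_\cC$ consist of $W_\cC$ and the vertices of those links of $\cL$ which are directed towards a hub in $\cC$. Let $\Omega$ be the union of these $\kappa$ disjoint sets, and fix a new cluster $\cC_0$. By Menger's theorem there are $t$ disjoint paths from $X_{\cC_0}$ to $\Omega$, each meeting $\Omega$ only in its last vertex. From them we can form at least $\sigma/2$ disjoint pairs, such that the two paths of a pair end in the same set $\Omega_\cC$. Hence some pair $P_1,P_2$ contains only $O(m\ell/\sigma)$ vertices of $V(\cL')$. Let $x,y\in\Omega_{\cC_1}$ be the last vertices of $P_1,P_2$.

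Call two vertices of $P_1\cup P_2$ a \emph{jump} if they lie in the set $W_\cC$ of the same new cluster. Add all jumps to $P_1\cup P_2$ as edges, and let $P^*$ be a shortest $xy$-path in the resulting graph. This path exists because the first vertices of $P_1,P_2$ form a jump. It contains a jump because $P_1,P_2$ are disjoint. For each new cluster $\cC$, it meets $W_\cC$ in at most one vertex or in exactly one jump. In particular, of any three consecutive inner vertices of $P^*$, at least one lies in $V(\cL')$. So by Step~2,
\[
|P^*|=O(m\ell/\sigma)=O(m\ell/h).
\]

\step{Step 4.}{Rerouting.}
Delete each jump from $P^*$, and extend the two resulting ends to hubs using ($**$). If $x$ and $y$ lie on the same link of $\cL$, delete the part of this link between them. Otherwise, for each of $x,y$ which lies on a link of $\cL$, delete the part of this link which comes after it. Use ($**$) to extend to hubs those of $x,y$ which lie in $W_{\cC_1}$. The pieces of $P^*$ and the remains of $\cL$ together form a set $\cM$ of disjoint links.

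Consider the multigraph which $\cM$ defines on the old clusters and on those new clusters which contain a jump of $P^*$. The pieces of $P^*$ give a trail through all these new clusters. If neither of $x,y$ lies on a link of $\cL$, this trail starts and ends at $\cC_1$. If exactly one link of $\cL$ meets $\{x,y\}$, the trail replaces this link. Otherwise $x,y$ lie on two different links directed towards $\cC_1$. Removing these two links from the Euler tour leaves two trails which start at $\cC_1$, and the new trail joins their other ends. In all cases the multigraph is Eulerian.

So ($*$) gives a tour on a set of hubs which properly contains $\cA$. Its excess exceeds that of $\cL$ by at most $O(\ell|P^*|)\le m\ell^3/h$. This contradicts the minimality of $h$. \hfill$\square$

\section{Ports and switches}\label{secports}

A \emph{switch} with \emph{terminals} $(a,b,p,q)$ is a subgraph $\Sigma$ of $G$ containing these four distinct vertices such that
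\begin{itemize}
\item $ab$ is an edge of $\Sigma$, and $\Sigma-\{a,b\}$ has a Hamilton path from $p$ to $q$;
\item $\Sigma$ is spanned by two disjoint paths, one from $a$ to $p$ and one from $b$ to $q$.
\end{itemize}
Gadgets of this kind are the building blocks of the sorting networks used in~\cite{dmmps,hmmp}. Call a non-empty set $Z\subseteq V$ \emph{scattered} if $|N^*(Z)|\ge\beta D|Z|/2$.

Our goal in this section is the following lemma. We refer to the vertices of $P$ as \emph{ports}. Properties (P3) and (P4) say that a small set cannot separate many ports from their hubs, even after the switches have been removed.

\begin{lemma}\label{ports}
Suppose that $G$ contains an $\cH$-tour with at most $m\ell^4$ vertices. Then there are sets $P,A\subseteq V$, a cycle $C$, and for each $p\in P$ a hub $H_p$ and a switch $\Sigma_p$ with terminals $(a_p,b_p,p,q_p)$, such that the following hold.
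\begin{itemize}
\item[(P1)] The switches are disjoint, and $C$ contains the edge $a_pb_p$ but no other vertex of $\Sigma_p$. Moreover $q_p\in V(H_p)$, and $p\in V(H_p)$ unless $p\in U$.
\item[(P2)] $|P|\le2m\ell$, the set $R:=V(C)\cup\bigcup_{p\in P}V(\Sigma_p)$ has at most $s$ vertices, and $A$ is sparse and disjoint from $R$.
\item[(P3)] If $Z$ is scattered and $|B|\le\ell|Z|$, then for at least $\beta\ell|Z|/8$ ports $p\in N^*(Z)$ there is a path in $G[A\setminus B]$ from $N^*(Z)$ to $V(H_p)$.
\item[(P4)] For every $B\subseteq V$, there are at most $|B|/2$ ports $p\in U$ for which $G[A\setminus B]$ has no path from $N(p)$ to $V(H_p)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\cL$ be the given tour. We may assume that $|\cL|\le2|\cH|$. Say that a stopped walk \emph{succeeds at} a hub $H$ if it avoids $V(\cL)$ and ends at a vertex $x\notin U$ with $H(x)=H$. For $W\subseteq V$, let
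\[
\mu_W(H):=\sum_{w\in W}\pr(\omega_w\text{ succeeds at }H).
\]
Call $H$ \emph{heavy for $W$} if $\mu_W(H)\ge|W|/(10|\cH|)$. Call $\omega_w$ \emph{good} if it succeeds at some hub $H$, and either $w\notin U$ or $H$ is heavy for $N(w)$.

Let $Z$ be scattered and let $W:=N^*(Z)$. Start a stopped walk from each vertex of $W$. By Proposition~\ref{walks}, the expected number of them which do not succeed is at most $m\ell^5+1\le|W|/10$. The expected number which succeed at a hub that is not heavy for $W$ is at most $|W|/10$. For $w\in U$, conditioning on the first step gives $\mu_{\{w\}}(H)\le\mu_{N(w)}(H)/D$. So each walk has probability at most $1/10$ of succeeding without being good. Altogether,
\begin{equation}\label{good}
\sum_{w\in W}\pr(\omega_w\text{ is good and succeeds at a hub which is heavy for }W)\ge|W|/2.
\end{equation}

\step{Step 1.}{Choosing $P$.}
Select each vertex independently with probability $\ell/D$, and run independent stopped walks from the selected vertices. Let $R_1$ be the union of these walks. Let $P$ be the set of selected vertices whose walk is good, and let $H_p$ be the hub at which $\omega_p$ succeeds. We claim that the following hold with probability $1-o(1)$.
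\begin{itemize}
\item[(a)] The walks are pairwise disjoint.
\item[(b)] $|P|\le2m\ell$, and $d_P(v)\le2\ell$ and $d_{R_1}(v)\le\ell^3$ for all $v\in V$.
\item[(c)] For each scattered $Z$, at least $\beta\ell|Z|/8$ ports $p\in N^*(Z)$ are such that $H_p$ is heavy for $N^*(Z)$.
\end{itemize}
By Proposition~\ref{walks}(i), the expected number of intersecting pairs of walks is at most $n(\ell^2/D)^2\le\ell^{-4}$. This gives (a). Similarly, $d_{R_1}(v)$ is bounded by a sum of independent variables in $[0,\ell]$ whose expectation is at most $\ell^2$. So (b) follows from Chernoff's bounds. By~\eqref{good}, a given $Z$ of size $j$ violates (c) with probability at most $e^{-\beta\ell j/32}$, and there are at most $n^j$ such sets. Fix an outcome satisfying (a)--(c).

\step{Step 2.}{Choosing $A$.}
Now select each vertex independently with probability $\ell^{-3}$, and run new independent stopped walks from the selected vertices. \emph{Reserve} those which succeed and avoid $R_1$, and let $A$ be their union.

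Let $Z$ be scattered, let $j:=|Z|$, and let $H$ be heavy for $W:=N^*(Z)$. Then $\mu_W(H)\ge2j\ell^7$, since $D\ge m\ell^8$. A walk from a uniformly random neighbour of a given vertex lies in $R_1$ at any given time with probability at most $\ell^3/D$, by (b). Hence $\sum_{w\in W}\pr(\omega_w\cap R_1\ne\emptyset)\le j\ell^4$. So the expected number of reserved walks which start in $W$ and succeed at $H$ is at least $j\ell^4$. By Chernoff's bounds, Proposition~\ref{walks}(i) and a union bound, we can fix an outcome with the following properties.
\begin{itemize}
\item[(d)] Each vertex lies on at most $\ell$ reserved walks and has at most $D/(2\ell)$ neighbours in $A$.
\item[(e)] If $Z$ is scattered and $H$ is heavy for $N^*(Z)$, then at least $\ell^3|Z|$ reserved walks start in $N^*(Z)$ and succeed at $H$.
\end{itemize}
A set $B$ meets at most $\ell|B|$ reserved walks. So (P3) follows from (c) and (e). To prove (P4), consider the pairs consisting of a port $p$ and a reserved walk which starts in $N(p)$ and meets $B$. By (b), there are at most $2\ell^2|B|$ such pairs. By (e) with $Z=\{p\}$, each port counted in (P4) lies in at least $\ell^3$ of them. So (P4) holds.

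\step{Step 3.}{Building the switches and $C$.}
All paths in this step are found one after another using Proposition~\ref{connect}. Their inner vertices avoid $A$, $V(\cL)$, the walks $\omega_p$ with $p\in P$, and all vertices used earlier. Apart from $A$, at most $s$ vertices will ever have to be avoided. So by (d), the set to be avoided is always sparse.

Let $p\in P$. Take a path on three unused vertices in $H_p$ and join its ends by another path. Since $H_p$ is bipartite, we obtain an even cycle $a\,u_1\dots u_r\,q\,v_r\dots v_1$ with $1\le r\le\ell/2$. For each $2\le i\le r$, join $u_i$ to $v_i$ by a path $L_i$ in $H_p$. Starting from either $u_1$ or $v_1$, we can traverse $L_2,\dots,L_r$ in turn and finish at $q$. So we have a switch with terminals $(a,u_1,v_1,q)$. Attach to it a path from $v_1$ to $p$, which runs in $H_p$ to the last vertex of $\omega_p$ and then within $\omega_p$. This gives a switch $\Sigma_p$ with terminals $(a,u_1,p,q)$ and at most $\ell^2$ vertices.

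Finally, add each edge $a_pb_p$ to $\cL$ as a link with both ends assigned to $H_p$. The result is still an $\cH$-tour. Follow an Euler tour of its reduced multigraph, and join consecutive links by paths in their common hub. This gives the cycle $C$. We have $|R|\le m\ell^4+\ell^2|P|+\ell(2|\cH|+|P|)\le s$, so (P1) and (P2) hold.
\end{proof}

\section{Covering the remaining vertices}\label{seccover}

Given the objects of Lemma~\ref{ports}, let $V':=V\setminus R$. Define a digraph $F_0$ on $V'\cup P$ as follows. Each edge of $G[V']$ gives an arc in both directions. For $p\in P$ and $v\in V'$, there is an arc from $v$ to $p$ if $vp\in E(G)$, and an arc from $p$ to $v$ if $q_pv\in E(G)$. So $p$ represents the path from $p$ to $q_p$ in $\Sigma_p$. In this section we establish the following lemma.

\begin{lemma}\label{cover}
$F_0$ contains disjoint directed cycles, each meeting $P$, which cover $P$ and all but at most $m^2\log^{16}n$ vertices of $V'$. If $G$ has no $\eps$-barrier, then they can be chosen to cover all of $F_0$.
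\end{lemma}

\subsection{A Hall-type condition}

Let $F$ be a digraph, possibly with loops, and let $P\subseteq V(F)$. For $Y\subseteq V(F)$, let $N^-(Y)$ be the set of vertices with an outneighbour in $Y$. Given $T\subseteq Y$, we say that $v\in N^-(Y)$ is \emph{safe for $(Y,T)$} if at least one of the following holds:
\begin{itemize}
\item[(S1)] $v\notin Y\setminus P$;
\item[(S2)] $v$ has an outneighbour in $T\cup(Y\cap P)$, or has a loop;
\item[(S3)] $v$ has no inneighbour in $Y$.
\end{itemize}
A safe vertex remains safe if we enlarge $T$ or add loops to $F$.

\begin{lemma}\label{hall}
Suppose that for every $Y\subseteq V(F)$ there is a set $T\subseteq Y$ such that at least $|Y|+|T|$ vertices are safe for $(Y,T)$. Then $V(F)$ can be partitioned into directed cycles, each of which is a loop or meets $P$.
\end{lemma}

For a finite simplicial complex $\cK$, let $\eta(\cK)$ be the largest $k\in\{0,1,\dots,\infty\}$ such that the reduced homology $\widetilde H_i(\cK;\mathbb Q)$ vanishes for all $i\le k-2$. A non-empty simplex has $\eta=\infty$. Given an element $e$ of the ground set, let $\cK-e$ consist of the faces avoiding $e$, and let $\cK/e$ consist of those faces $f$ of $\cK-e$ for which $f\cup\{e\}\in\cK$. The exact sequence $\widetilde H_i(\cK-e)\to\widetilde H_i(\cK)\to\widetilde H_{i-1}(\cK/e)$ shows that
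\begin{equation}\label{mv}
\eta(\cK)\ge\min\{\eta(\cK-e),\,\eta(\cK/e)+1\}.
\end{equation}
We use the topological Hall theorem of Aharoni and Haxell~\cite{ah}, in the homological form due to Meshulam.

\begin{theorem}[\cite{mesh1,mesh2}]\label{tophall}
Let $E_1,\dots,E_k$ be a partition of the ground set of a simplicial complex $\cK$. Suppose that for every non-empty $I\subseteq\{1,\dots,k\}$, the subcomplex induced by $\bigcup_{i\in I}E_i$ has $\eta\ge|I|$. Then some face of $\cK$ contains exactly one element of each $E_i$.
\end{theorem}

For a multidigraph $\Gamma$ without loops, let $\cK(\Gamma)$ be the complex whose faces are the sets of arcs which have distinct tails and contain no directed cycle. These complexes were studied by Kozlov~\cite{kozlov}.

\begin{proposition}\label{forests}
Let $\Gamma$ be a multidigraph without loops on $X\cup\{z\}$, where $z\notin X$ has no outneighbours. Let $T\subseteq X$, and suppose that each vertex of $X\setminus T$ sends an arc to $T\cup\{z\}$. Then $\eta(\cK(\Gamma))\ge|X|-|T|$.
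\end{proposition}

\begin{proof}
We use induction on the number of arcs. For each vertex of $X\setminus T$, mark one arc from it to $T\cup\{z\}$. If all arcs are marked, then $\cK(\Gamma)$ is a simplex with $|X|-|T|$ vertices, and the bound holds. Otherwise let $e$ be an unmarked arc, from $v$ to $u$ say. By induction, $\eta(\cK(\Gamma)-e)\ge|X|-|T|$.

Obtain $\Gamma'$ by deleting all arcs with tail $v$, merging $v$ into $u$, and deleting loops. Then $\cK(\Gamma)/e=\cK(\Gamma')$. Let $T':=T$ if $v\notin T$, and let $T':=(T\cup\{u\})\setminus\{v,z\}$ if $v\in T$. The marked arcs show that $\Gamma'$ and $T'$ satisfy the hypothesis. So $\eta(\cK(\Gamma'))\ge|X|-1-|T|$, and~\eqref{mv} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{hall}]
Call a directed cycle \emph{forbidden} if it avoids $P$ and is not a loop. Let $\cK$ be the complex of all sets of arcs of $F$ which have distinct tails and contain no forbidden cycle. Partition the arcs according to their heads. A face with one arc in each class gives the required cycles. So by Theorem~\ref{tophall}, it suffices to show that $\eta(\cK_Y)\ge|Y|$ for each $Y$, where $\cK_Y$ is the subcomplex induced by the arcs with head in $Y$.

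Let $X:=N^-(Y)$. Take the arcs with head in $Y$, and redirect to a new vertex $z$ all those which lie on no forbidden cycle of $F[Y]$. This gives a multidigraph $\Gamma$ on $X\cup\{z\}$ with $\cK(\Gamma)=\cK_Y$. Let $T$ be as in the hypothesis. In $\Gamma$, each safe vertex sends an arc to $(T\cap X)\cup\{z\}$. Apply Proposition~\ref{forests} to the set $T'$ which consists of $T\cap X$ and the unsafe vertices of $X$. We obtain $\eta(\cK_Y)\ge|X|-|T'|\ge|Y|$.
\end{proof}

\subsection{Deleting some arcs}\label{delete}

The digraph $F_0$ itself need not satisfy the hypothesis of Lemma~\ref{hall}. The reason is that a vertex with just one neighbour in $Y$ may lie on a $2$-cycle of $F_0[Y]$. To make use of such vertices, we restrict the inneighbourhoods of a few random vertices, so that (S3) applies to them.

For $(M^*,Y^*)\in\cN$, write $\partial^*:=\partial(M^*,Y^*)$, $J:=Y^*\setminus M^*$ and $K:=M^*\setminus Y^*$. Let $f:=1_J-1_K=1_{Y^*}-1_{M^*}$. By the triangle inequality,
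\begin{equation}\label{JK}
e(J,\ov K)+e(K,\ov J)=\sum_{uv\in E(G)}|f(u)+f(v)|\le\partial^*.
\end{equation}
Call the pair \emph{critical} if $\partial^*\le25sD$ and $|J|\ge D/2$. Then $(J,K)$ satisfies (B1) and (B2), and $|K|\le|J|+25s$. Counting the edges at $J\cap U$ by Proposition~\ref{leftover}, and those at $J\cap A$ using that $A$ is sparse, we obtain
\[
|J\cap(U\cup A\cup R)|\le50s+4\beta(|J|+|K|)+|K|/\ell+s\le10\beta|J|.
\]
Suppose that $G$ has no $\eps$-barrier. Then (B3) fails for each critical pair, so there is a matching of more than $\eps|J|/2$ edges $vu$ with $v\in J$ and $u\notin K$. Fix such a matching for each critical pair, and keep only the edges with $v\notin U\cup A\cup R$. At least $\eps D/6$ edges remain.

Let $Q$ contain each vertex of $V\setminus(U\cup A\cup R)$ independently with probability $\ell^{-2}$. Call a remaining matching edge $vu$ \emph{useful} if $u\notin Q$, and $v\in Q$ holds precisely when $u\in Y^*$. The edges of a matching are useful independently, each with probability at least $1/(2\ell^2)$. For $(M^*,Y^*)\in\cN$, let $b(v)$ be the number of neighbours of $v$ outside $M^*$ if $v\in Y^*$, and the number of neighbours inside $M^*$ otherwise. So $\sum_{v\in V}b(v)=\partial^*$. Since $|\cN|=2^{O(m)}$, Chernoff's bounds allow us to fix $Q$ such that
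\begin{itemize}
\item[(Q1)] $d_Q(v)\le2D/\ell^2$ for all $v\in V$;
\item[(Q2)] $\sum_{v\in Q}b(v)\le\partial^*/\ell+m\ell D$ for each pair in $\cN$;
\item[(Q3)] if $G$ has no $\eps$-barrier, then each critical pair has at least $60s\ell$ useful edges.
\end{itemize}
Obtain $F$ from $F_0$ by deleting, for each $v\in Q$, all arcs into $v$ except those from $N^*(v)\setminus(Q\cup R)$.

If $G$ has no $\eps$-barrier, let $Q':=\emptyset$. Otherwise choose a set $Q'$ of at most $480ms\ell\le m^2\log^{16}n$ vertices such that $|Q'\cap J|\ge60s\ell$ for each critical pair. A random set of density $240s\ell/D$ will do. Obtain $F'$ from $F$ by adding a loop at each vertex of $Q'\cap V'$.

\subsection{Proof of Lemma~\ref{cover}}

It suffices to show that $F'$ and $P$ satisfy the hypothesis of Lemma~\ref{hall}. Fix $Y\subseteq V'\cup P$ and let $Y':=Y\cap V'$. Below, inneighbours, outneighbours and $N^-(Y)$ refer to $F$.

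By (Q1) and Fact~\ref{dominate}, some $T_0\subseteq Y'\setminus Q$ with $|T_0|\le m\ell$ contains an outneighbour of each $v\in V'$ with $d_{Y'}(v)\ge D/4$. Starting from $T_0$, repeatedly add a vertex of $Y'$ if at least two of its inneighbours in $V'$ have no outneighbour in the current set. Let $T_1$ be the final set, and let $M:=N^-(T_1)\cap V'$. All vertices of $M$ are safe for $(Y,T_1)$, and
\begin{equation}\label{one}
\text{each vertex of $Y'$ has at most one inneighbour in $V'\setminus M$.}
\end{equation}
Let $\partial:=\partial(M,Y')$. Each vertex of $T_1\setminus T_0$ accounts for two vertices of $M$ with more than $3D/4$ neighbours outside $Y'$. Hence
\begin{equation}\label{T1}
|T_1|\le m\ell+\frac{2\partial}{3D}.
\end{equation}

Apply Lemma~\ref{net} to $(M,Y')$ to obtain $(M^*,Y^*)$ and $\Delta$. Define $J$, $K$ and $b$ as in Subsection~\ref{delete}. Consider any $v\in Y'\cap Q$. If $v\in Y^*$, then $v$ has at most $b(v)+d_\Delta(v)$ neighbours outside $M$. If $v\notin Y^*$, then $b(v)+d_\Delta(v)\ge d_M(v)\ge\beta D/2$, by~\eqref{one} and (Q1). So (Q1) and (Q2) give
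\[
e(\ov M,Y'\cap Q)\le\frac2\beta\sum_{v\in Q}\big(b(v)+d_\Delta(v)\big)\le\frac2\beta\Big(\frac{3\partial}\ell+m\ell D\Big).
\]
Moreover, $e(\ov M,Y'\setminus Q)\le n+sD$ by~\eqref{one}. Thus $e(\ov M,Y')\le\partial/20+2sD$. Together with~\eqref{count}, \eqref{T1} and $|P|\le2m\ell$, this yields
\begin{equation}\label{surplus}
|M|-|Y|-|T_1|\ge\frac{\partial}{5D}-5s.
\end{equation}
If $\partial\ge25sD$, we can take $T:=T_1$. So we may assume that $\partial\le25sD$, and hence that $|\Delta|\le25s\ell$.

\step{Case 1.}{$|J|\ge D/2$.}

\medskip\noindent
Then $(M^*,Y^*)$ is critical. Let $T:=T_1\cup(\Delta\cap Y')$. By~\eqref{surplus}, it suffices to find $30s\ell$ vertices outside $M$ which are safe for $(Y,T)$. Note that $J\setminus\Delta\subseteq Y'\setminus M$. So if $G$ has an $\eps$-barrier, we can take the vertices of $(Q'\cap J)\setminus\Delta$, which have loops in $F'$.

Otherwise, by (Q3), at least $30s\ell$ useful edges $vu$ avoid $\Delta\cup R$. We show that each of them has a safe end outside $M$. Suppose first that $u\notin Y^*$. As $u\notin K\cup\Delta$, we have $u\notin M\cup Y$. Since $v\notin Q$, there is an arc from $u$ to $v$. So $u$ is safe by (S1).

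Suppose instead that $u\in Y^*$. Then $u\in Y'\setminus Q$, so $v\in N^-(Y)$. If $v$ has no inneighbour in $Y$, it is safe by (S3). So let $w\in Y$ be an inneighbour of $v$. Since $v\in Q$, we have $w\in N^*(v)\setminus(Q\cup R)$. Since $v\notin M\cup\Delta$, Lemma~\ref{net}(iii) gives $w\in\Delta$. So $w\in T$. As $w\notin Q$, there is an arc from $v$ to $w$, and $v$ is safe by (S2).

\step{Case 2.}{$|J|<D/2$.}

\medskip\noindent
Each vertex of $K$ has more than $D/2$ neighbours outside $J$, so $|K|\le50s$ by~\eqref{JK}. Hence $|M\setminus Y|\le26s\ell$. Let $B:=N^-(Y)\setminus Y$. All vertices of $B$ are safe by (S1). So if $|B|\ge27s\ell$, then~\eqref{surplus} shows that we can take $T:=T_1$. Thus we may assume that $|B|\le27s\ell$. Then $X:=B\cup R\cup Q$ is sparse. We now discard $T_1$ and make an exact count.

Let $Y_0:=Y'\setminus Q$. Any inneighbour of a vertex of $Y$ lies in $X$ or in $Y_0$. It follows that $Y_0$ is a union of components of $G-X$, and that
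\begin{equation}\label{closed}
N^*(v)\setminus X\subseteq Y_0\ \text{ for }v\in Y',\qquad N(p)\setminus X\subseteq Y_0\ \text{ for }p\in Y\cap P.
\end{equation}
In particular, $Y'\subseteq N^-(Y)$. By Proposition~\ref{connect}, a hub $H$ which meets $Y_0$ satisfies $V(H)\setminus X\subseteq Y_0$. Since $q_p\in V(H_p)$, we deduce that
\begin{equation}\label{inside}
\text{if $H_p$ meets $Y_0$, then $p\in N^-(Y)$.}
\end{equation}
Note also that $A\setminus B$ avoids $X$. So a path in $G[A\setminus B]$ which starts in one of the neighbourhoods in~\eqref{closed} lies in $Y_0$.

Consider a vertex $p\in Y\setminus N^-(Y)$. It must be a port, and $H_p$ avoids $Y_0$ by~\eqref{inside}. By~\eqref{closed} we have $p\notin V(H_p)$, and so $p\in U$ by (P1). Moreover, $G[A\setminus B]$ has no path from $N(p)$ to $V(H_p)$. By (P4) there are at most $|B|/2$ such ports. Hence
\begin{equation}\label{exact}
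|N^-(Y)|\ge|Y|+|B|/2.
\end{equation}

Let $Z_0$ be the set of vertices of $Y'$ with no outneighbour in $Y\cap P$. By~\eqref{exact}, it suffices to find $T\subseteq Y$ with $|T|\le|B|/2$ which contains an outneighbour of each vertex of $Z_0$. Indeed, all vertices of $N^-(Y)$ are then safe. We may assume that $Z_0\ne\emptyset$. Let $Z$ be a maximal scattered subset of $Z_0$, and let $j:=|Z|$ and $W:=N^*(Z)$. By maximality, $|N^*(v)\cap W|\ge\beta D/2$ for each $v\in Z_0$. So by~\eqref{closed}, each $v\in Z_0$ has at least $\beta D/3$ outneighbours in $W\cap Y_0$. As $|W|\le jD$, Fact~\ref{dominate} gives a suitable set $T$ of size $O(j\log n)$.

It remains to show that $|B|\ge\beta\ell j/8$, since this exceeds $2|T|$. We may assume that $|B|\le\ell j$. Then (P3) gives $\beta\ell j/8$ ports $p\in W$ for which $H_p$ meets $Y_0$. They lie in $N^-(Y)$ by~\eqref{inside}. Each is an outneighbour of a vertex of $Z_0$, so none of them lies in $Y$. Hence they all lie in $B$, as required. \hfill$\square$

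\section{The proofs of Theorems~\ref{tough} and~\ref{main}}\label{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $t\le2$, then $G$ is Hamiltonian by the theorems of Dirac and of Jackson~\cite{jackson}. So let $t\ge3$, and apply Lemmas~\ref{tour}, \ref{ports} and~\ref{cover} in turn. In each directed cycle given by Lemma~\ref{cover}, replace every port $p$ by the Hamilton path of $\Sigma_p-\{a_p,b_p\}$ from $p$ to $q_p$. We obtain disjoint cycles $C_1,\dots,C_k$ in $G-V(C)$. Together with $C$ they cover all but at most $(n/D)^2\log^{16}n$ vertices, and they cover all vertices if $G$ has no $\eps$-barrier.

For each $i$ in turn, choose a port $p$ on $C_i$. Replace the edge $a_pb_p$ and the path from $p$ to $q_p$ by the two paths which span $\Sigma_p$ and join $a_p$ to $p$ and $b_p$ to $q_p$. This merges $C_i$ into the current cycle and does not affect the other switches. We end with a single cycle on $V(C)\cup V(C_1)\cup\dots\cup V(C_k)$.
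\end{proof}

\begin{proof}[Proof of Theorem~\ref{tough}]
We may assume that $\eps\le1$. If $G$ is not Hamiltonian, then Theorem~\ref{main} gives an $(\eps/5)$-barrier $(J,K)$. By (B1) and (B2),
\[
|K|\le|J|+(n/D)\log^{13}n\le(1+\eps/5)|J|.
\]
Let $X$ be the set given by (B3), and let $S:=K\cup X$. Every vertex of $J\setminus X$ is isolated in $G-S$. So $G-S$ has at least $(1-\eps/5)|J|\ge2$ components, while
\[
|S|\le(1+2\eps/5)|J|<(1+\eps)(1-\eps/5)|J|.
\]
Thus $G$ is not $(1+\eps)$-tough.
\end{proof}

\end{document}
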